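\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\head}[1]{\bigskip\noindent\textbf{#1}}
\newcommand{\eop}{\hfill$\square$}

\begin{document}

\title{The homology of weighted homogeneous links}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The link of a weighted homogeneous isolated singularity carries an action of the circle. Applying the Gysin sequence of this action to the link and to the fixed sets of the subgroups of prime power order, we determine the integral homology of the link of every weighted homogeneous isolated complete intersection. For hypersurfaces this proves the formula conjectured by Orlik in 1972. Orlik's stronger conjecture, on the integral monodromy, is proved over the $p$-adic integers for every $p$, over the integers for the sum of two copies of the Milnor lattice, and in full for surface singularities.

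\begin{description}
\item[2020 Mathematics Subject Classification:] 32S55, 32S25, 55N91
\item[Key words:] Links of singularities; Gysin sequence; Orlik's conjecture; Monodromy.
\end{description}
\end{abstract}

\section{Introduction}

Let the circle $S^1$ act on $\C^N$ with positive weights $w_1,\dots,w_N$, and let $f_1,\dots,f_r$ be weighted homogeneous polynomials of positive degrees $d_1,\dots,d_r$, where $n:=N-r\geq 1$. Assume that the differentials $df_j$ are linearly independent at every common zero other than the origin. The \textsl{link}
\[
L=\{f_1=\cdots=f_r=0\}\cap S^{2N-1}
\]
is then a closed oriented manifold of dimension $2n-1$. Such links are a basic source of exotic spheres, contact manifolds and Sasaki--Einstein metrics \cite{BG,Mi}. The purpose of this paper is to express the integral homology of $L$ by the weights and the degrees. We allow $r=0$, and the weights need not be coprime.

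Milnor \cite{Mi} and Hamm \cite{Ha} proved that $L$ is $(n-2)$-connected. So the only group in question is $H_{n-1}(L)\cong H^n(L)$. Its rank is a known function of the weights and the degrees \cite{Di,MO}, and the problem is to find its torsion. Write $E^*(L)$ for the integral cohomology of the Borel construction $ES^1\times_{S^1}L$. The circle bundle $c:ES^1\times L\to ES^1\times_{S^1}L$ has the Gysin sequence
\begin{equation}
\cdots\to E^{i}(L)\xrightarrow{c^*}H^i(L)\xrightarrow{\theta}E^{i-1}(L)\xrightarrow{\omega}E^{i+1}(L)\to\cdots,\tag{1.1}
\end{equation}
where $\omega$ is the Euler class. We shall extract the torsion from this sequence.

For $k\geq 1$ let $L_k\subseteq L$ be the fixed set of the subgroup $\mu_k\subset S^1$ of order $k$, and put
\[
n_k:=\#\{i:\ k\mid w_i\}-\#\{j:\ k\mid d_j\}.
\]
If $n_k\geq1$, then $L_k$ is again a link, of dimension $2n_k-1$ (Lemma 2.1). In that case let $b_k$ be the rank of $\widetilde H_{n_k-1}(L_k)$. For $j\geq 1$ define
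\begin{equation}
\delta_j(k):=\begin{cases}
1&\text{if } n_k\geq 1,\ n-n_k \text{ is odd, and } j\leq b_k,\\
-n_k&\text{if } n_k<0,\ n \text{ is even, and } j=1,\\
0&\text{otherwise.}
\end{cases}\tag{1.2}
\end{equation}

\head{Theorem A.} \textsl{For $n\geq2$ one has}
\begin{equation}
H_{n-1}(L)\cong\Z^{b_1}\oplus\bigoplus_{j\geq1}\Z/a_j,\qquad a_j=\prod_{p\ \mathrm{prime}}\ \prod_{s\geq1}p^{\,\delta_j(p^s)}.\tag{1.3}
\end{equation}

\bigskip

Suppose next that $r=1$, so that $L$ is defined by one polynomial $f$ of degree $d$. Write $d/w_i=u_i/v_i$ in lowest terms. For $I\subseteq\{1,\dots,N\}$ set
\begin{equation}
\kappa_I:=\sum_{J\subseteq I}(-1)^{|I|-|J|}\,\frac{\prod_{i\in J}(u_i/v_i)}{\mathrm{lcm}\{u_i:\ i\in J\}},\tag{1.4}
\end{equation}
where the fraction is $1$ for $J=\emptyset$. For the proper subsets $I$ define numbers $c_I$ recursively by
\begin{equation}
\prod_{J\subseteq I}c_J=\gcd\{u_i:\ i\notin I\}.\tag{1.5}
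\end{equation}
Milnor and Orlik \cite{MO} showed that $b_1=\kappa_{\{1,\dots,N\}}$. The following formula for the torsion was conjectured by Orlik \cite{O}; see also \cite[\S9.3]{BG}.

\head{Theorem B.} \textsl{Let $L$ be the link of a weighted homogeneous isolated hypersurface singularity in $N\geq3$ variables. The torsion subgroup of $H_{N-2}(L)$ is $\bigoplus_{j\geq1}\Z/a_j$, where $a_j$ is the product of those $c_I$ for which $N-|I|$ is odd and $\kappa_I\geq j$.}

\bigskip

In the same paper Orlik made a stronger conjecture, which describes the monodromy on the Milnor lattice over $\Z$. Theorem C in Section 6 proves it over every ring of $p$-adic integers, and over $\Z$ for the sum of two copies of the lattice. It also proves the conjecture itself when $N\leq3$, and when the $u_i$ are totally ordered by divisibility. We do not prove the stronger conjecture in general.

Several cases of these statements were known. For $N=3$ the link is a Seifert manifold, whose invariants were found by Orlik and Wagreich \cite{OW}. For $N=4$ Theorem B follows from Koll\'ar's work on Seifert $5$-manifolds \cite{K}, as explained in \cite{BG}. Randell \cite{R} computed the homology of the Brieskorn--Pham links and of the Brieskorn complete intersections. Orlik and Randell \cite{OR} studied the polynomials of chain type. The most general result known to us is due to Hertling and Mase \cite{HM}, who proved the monodromy conjecture, and hence Theorem B, for all Thom--Sebastiani sums of polynomials of chain type and of cycle type. In higher dimensions these results depend on a special form of the equations. No such form is required here.

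Our approach is taken from Duan's computation of $H^*(PU(n))$ \cite{D}. He recovers the torsion from the Gysin sequence of $U(n)\to PU(n)$, evaluating the operator $\theta$ by a recurrence that relates the index $p^s$ to $p^{s-1}$. In his setting the total space is known and the base is to be found. Here the total space is the unknown, and the recurrence runs along the fixed sets $L\supseteq L_p\supseteq L_{p^2}\supseteq\cdots$. Its steps are supplied by Borel's localization theorem \cite{B}. Section 2 describes the fixed sets. In Section 3 we identify the kernel and the cokernel of $c^*\theta$ with two finite groups formed from $E^*(L)$. Section 4 gives the recurrence for these groups, and Section 5 contains the proofs of Theorems A and B. Section 6 treats the monodromy and two examples.

\section{The fixed sets $L_k$ and the numbers $c_I$}

Let $\C(m)$ be the representation of $S^1$ of weight $m$. We use the same symbol for the corresponding trivial equivariant line bundle, and choose the sign of $\omega$ so that its equivariant Euler class is $m\omega$. Let $V_k\subseteq\C^N$ be the fixed space of $\mu_k$. Its coordinates are the $z_i$ with $k\mid w_i$.

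\head{Lemma 2.1.} \textsl{The set $L_k$ is nonempty if and only if $n_k\geq1$. In that case}

\textsl{i) the polynomials $f_j|V_k$ with $k\mid d_j$ satisfy the assumptions of Section 1, and $L_k$ is their link;}

\textsl{ii) the normal bundle $\mathcal N$ of $L_k$ in $L$ is an equivariant complex bundle with}
\begin{equation}
\mathcal N\oplus\bigoplus_{k\nmid d_j}\C(d_j)\cong\bigoplus_{k\nmid w_i}\C(w_i).\tag{2.1}
\end{equation}

\noindent\textbf{Proof.} If $k\nmid d_j$, then $f_j$ vanishes on $V_k$. So $L_k$ is cut out of the unit sphere of $V_k$ by the $f_j$ with $k\mid d_j$. For $n_k\geq1$ there are fewer equations than variables, and $L_k\neq\emptyset$.

Conversely let $z\in L_k$. The Jacobian at $z$ is a surjective $\mu_k$-linear map $\bigoplus\C(w_i)\to\bigoplus\C(d_j)$. It is therefore the sum of a surjection between the $\mu_k$-fixed parts and a surjection between their invariant complements. The first surjection gives i). Its kernel has dimension $n_k$ and contains the tangent vector of the orbit of $z$, so that $n_k\geq1$. The kernel of the second surjection is $\mathcal N_z$, which gives ii).\eop

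\bigskip

For a prime power $q>1$ put $I(q):=\{i:\ q\nmid u_i\}$.

\head{Lemma 2.2.} \textsl{For a proper subset $I$, the exponent of a prime $p$ in $c_I$ is the number of integers $l\geq1$ with $I(p^l)=I$.}

\head{Proof.} The power $p^l$ divides all the $u_i$ with $i\notin I$ if and only if $I(p^l)\subseteq I$. Hence the numbers described in the lemma satisfy (1.5).\eop

\section{The Gysin sequence of the circle action}

We abbreviate $E^i(L)$ and $H^i(L)$ to $E^i$ and $H^i$. For an equivariant embedding $\iota$ of closed oriented $S^1$-manifolds with complex normal bundle, let $\iota_*$ denote the push-forward, in both ordinary and equivariant cohomology. We use the following standard properties.

\begin{quote}
a) The map $\iota_*$ commutes with $\theta$ and with multiplication by $\omega$. In the top degree of ordinary cohomology it preserves the value on the fundamental class.

b) The composition $\iota^*\iota_*$ is multiplication by the Euler class of the normal bundle.

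c) If the image of $\iota$ is the transverse zero set of an equivariant section of a complex bundle, then $\iota_*(1)$ is the Euler class of that bundle.
\end{quote}

\subsection{The groups $\Gamma^0$ and $\Gamma^1$}

All the isotropy groups on $L$ are finite, so $E^*\otimes\Q=H^*(L/S^1;\Q)$. Together with (1.1) this shows that
\begin{equation}
E^i\text{ is finite and }\omega:E^i\to E^{i+2}\text{ is bijective, for } i\geq 2n-1.\tag{3.1}
\end{equation}
Since $H^{2n-1}$ is free, the map $c^*:E^{2n-1}\to H^{2n-1}$ is zero. Thus (1.1) contains the exact sequence
\[
0\to H^{2n-1}\xrightarrow{\theta}E^{2n-2}\xrightarrow{\omega}E^{2n}\to0.
\]
Let $H_0^{2n-1}\subset H^{2n-1}$ consist of the classes that vanish on $[L]$. It is zero for $n\geq2$, as $L$ is then connected. Put
\[
P(L):=E^{2n-2}/\theta(H^{2n-1}_0),
\]
and let $\eta\in P(L)$ be the image under $\theta$ of a class with value $1$ on $[L]$. We obtain the exact sequence
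\begin{equation}
0\to\Z\eta\to P(L)\xrightarrow{\omega}E^{2n}\to0.\tag{3.2}
\end{equation}

\head{Lemma 3.1.} \textsl{Let $\lambda:L\to S^{2N-1}$ be the inclusion. The formula $\lambda_*(x)=\deg(x)\,\omega^{N-1}$ defines a homomorphism $\deg:P(L)\to\Z$, and}
\begin{equation}
\deg(\eta)=\pm w_1\cdots w_N,\qquad \deg(\omega^{n-1})=d_1\cdots d_r.\tag{3.3}
\end{equation}

\noindent\textbf{Proof.} One has $E^*(S^{2N-1})=\Z[\omega]/\langle w_1\cdots w_N\,\omega^N\rangle$. By (3.2), the class $\eta$ of the sphere is therefore $\pm w_1\cdots w_N\,\omega^{N-1}$. By a), the map $\lambda_*$ kills $\theta(H_0^{2n-1})$ and carries $\eta$ to this class. By c) we have $\lambda_*(1)=d_1\cdots d_r\,\omega^r$, which gives the second formula.\eop

\head{Definition 3.2.} We put
\[
\Gamma^0(L):=P(L)/\Z\omega^{n-1},\qquad\Gamma^1(L):=E^{2n-1}(L),
\]
and read the upper index of $\Gamma$ modulo $2$. Both groups are finite by (3.1)--(3.3). They depend on the action as well as on the manifold.\eop

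\subsection{The operator $c^*\theta$}

Let $\overline H^{n-1}$ be the reduced cohomology group of $L$ in degree $n-1$. It is free of rank $b_1$. Let $\overline H^n$ be $H^n$ if $n\geq2$, and $H^1_0$ if $n=1$. The composition $c^*\theta$ induces a map $\beta:\overline H^n\to\overline H^{n-1}$.

\head{Lemma 3.3.} \textsl{There is an exact sequence}
\begin{equation}
0\to\Gamma^n(L)\to\overline H^n\xrightarrow{\beta}\overline H^{n-1}\to\Gamma^{n-1}(L)\to0.\tag{3.4}
\end{equation}
\textsl{In particular, $\Gamma^n(L)$ is the torsion subgroup of $H^n(L)$.}

\head{Proof.} If $n=1$, then $L$ is a finite union of orbits. So $E^0=H^0$ and $E^1=0$, and the cokernel of $\beta$ is $\Gamma^0$ by definition. This group is finite, and $\beta$ is a map between free groups of the same rank. Hence $\ker\beta=0=\Gamma^1$.

Assume that $n\geq2$. We cut (1.1) off at the zero map $E^{2n-1}\to H^{2n-1}$. The Gysin sequence of a point, cut off at the same place, is exact as well. It maps injectively to the sequence of $L$, because $1,\omega,\dots,\omega^{n-1}$ have infinite order by (3.3). The quotient is an exact sequence
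\[
\cdots\to\widetilde E^{i-2}\xrightarrow{\omega}\widetilde E^i\xrightarrow{c^*}\widetilde H^i\xrightarrow{\theta}\widetilde E^{i-1}\to\cdots\to\widetilde E^{2n-3}\xrightarrow{\omega}\widetilde E^{2n-1}\to0,
\]
where $\widetilde E^{2i}=E^{2i}/\Z\omega^i$ and $\widetilde E^{2i+1}=E^{2i+1}$. In particular $\widetilde E^{2n-2}=\Gamma^0$ and $\widetilde E^{2n-1}=\Gamma^1$.

By connectivity and Poincar\'e duality, the groups $\widetilde H^i$ in this sequence vanish for $i\neq n-1,n$. Starting from degree zero we find that $\widetilde E^i=0$ for $i\leq n-2$, and that $c^*:\widetilde E^{n-1}\to H^{n-1}$ is bijective. The next part of the sequence becomes
\[
0\to\widetilde E^n\to H^n\xrightarrow{\beta}H^{n-1}\to\widetilde E^{n+1}\to0.
\]
The remaining part says that $\omega:\widetilde E^i\to\widetilde E^{i+2}$ is bijective for $n\leq i\leq2n-3$. Hence $\widetilde E^n\cong\Gamma^n$ and $\widetilde E^{n+1}\cong\Gamma^{n-1}$, which proves (3.4).

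The last assertion holds because $\Gamma^n$ is finite and $\overline H^{n-1}$ is free.\eop

\section{A recurrence along the powers of a prime}

Fix a prime $p$, and write $\Gamma^e(L)_p$ for the $p$-primary component of $\Gamma^e(L)$. The recurrence has two steps. The first replaces $L$ by $L_p$ and keeps the action. The second keeps the manifold and divides the weights by $p$.

\head{Lemma 4.1.} \textsl{i) If $L_p\neq\emptyset$, then $\Gamma^e(L)_p\cong\Gamma^e(L_p)_p$ for $e=0,1$.}

\textsl{ii) If $L_p=\emptyset$, then $\Gamma^1(L)_p=0$, and $\Gamma^0(L)_p$ is cyclic of order $p^m$, where $m=-\sum_{s\geq1}n_{p^s}$.}

\head{Proof.} We localize all groups at $p$. An orbit $S^1/\mu_k$ outside $L_p$ has $p\nmid k$, so its equivariant cohomology $H^*(B\mu_k)$ vanishes in positive degrees. By induction over a finite equivariant cell decomposition, $E^i(L,L_p)=0$ for large $i$. In view of (3.1), the inclusion $\iota:L_p\to L$ induces isomorphisms
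\begin{equation}
\iota^*:E^i(L)\cong E^i(L_p),\qquad i\geq2n-1.\tag{4.1}
\end{equation}
This proves both assertions about $\Gamma^1$.

Suppose that $L_p=\emptyset$. Then $P(L)=\Z_{(p)}\eta$ by (3.2) and (4.1), and (3.3) gives
\[
\omega^{n-1}=\pm\frac{d_1\cdots d_r}{w_1\cdots w_N}\,\eta.
\]
The exponent of $p$ in this fraction is $-\sum_{s\geq1}n_{p^s}$, which proves ii).

Suppose that $L_p\neq\emptyset$, and consider the unit
\[
\varepsilon:=\prod_{p\nmid w_i}w_i\Big/\prod_{p\nmid d_j}d_j\in\Z_{(p)}.
\]
By (2.1) we have $e(\mathcal N)\prod_{p\nmid d_j}(d_j\omega)=\prod_{p\nmid w_i}(w_i\omega)$. By (3.1) we may cancel powers of $\omega$ in the degrees $\geq2n_p-1$. Hence
\begin{equation}
\iota^*\iota_*(y)=\varepsilon\,\omega^{n-n_p}y,\qquad y\in E^{2n_p}(L_p).\tag{4.2}
\end{equation}
It follows from (4.1) and (4.2) that $\iota_*:E^{2n_p}(L_p)\to E^{2n}(L)$ is bijective. By a), $\iota_*$ maps the sequence (3.2) of $L_p$ to that of $L$, with $\iota_*(\eta)=\eta$. So $\iota_*:P(L_p)\to P(L)$ is bijective.

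It remains to show that the element
\[
x:=\iota_*(\omega^{n_p-1})-\varepsilon\,\omega^{n-1}\in P(L)
\]
is zero. Taking $y=\omega^{n_p}$ in (4.2) gives $\iota^*(\omega x)=0$. Thus $x\in\Z_{(p)}\eta$ by (4.1) and (3.2). By Lemma 2.1, $L_p$ is the transverse zero set in $S^{2N-1}$ of the $f_j$ with $p\mid d_j$ and the $z_i$ with $p\nmid w_i$. Property c) therefore gives
\[
\deg(\iota_*\omega^{n_p-1})=\prod_{p\mid d_j}d_j\prod_{p\nmid w_i}w_i=\varepsilon\,d_1\cdots d_r.
\]
By (3.3) we get $\deg(x)=0$. Since $\deg(\eta)\neq0$, this forces $x=0$.\eop

\bigskip

Write $\Gamma^e(L)_p\cong\bigoplus_{j\geq1}\Z/p^{\gamma^e_j(L)}$, with $\gamma^e_1(L)\geq\gamma^e_2(L)\geq\cdots\geq0$.

\head{Lemma 4.2.} \textsl{Suppose that $p$ divides all the weights and degrees of $L$. Let $L'$ be the same link with the weights and degrees divided by $p$. Then}
\begin{equation}
\gamma^e_j(L)=\begin{cases}\gamma^e_j(L')+1&\text{\textsl{if $n-e$ is odd and $j\leq b_1$,}}\\ \gamma^e_j(L')&\text{\textsl{otherwise.}}\end{cases}\tag{4.3}
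\end{equation}

\noindent\textbf{Proof.} By Lemma 3.3 the group $\Gamma^n$ does not depend on the action. To treat $\Gamma^{n-1}$, let $\alpha:S^1\times L\to L$ be the action. The pull-back of the bundle $c$ along itself is trivial. Up to homotopy equivalence its total space is $S^1\times L$, and the two maps to $L$ are $\alpha$ and the projection. Since $\theta$ is integration along the fibre, $c^*\theta(x)$ is, up to sign, the slant product of $\alpha^*(x)$ with $[S^1]$.

The action on $L$ is obtained from that on $L'$ by the map $S^1\to S^1$ of degree $p$. Hence $\beta=p\beta'$. By (3.4), $\beta'$ induces an injection from $\overline H^n$ modulo torsion to $\overline H^{n-1}$. Both groups are free of rank $b_1$, and the cokernel is $\Gamma^{n-1}(L')$. Passing to $p\beta'$ multiplies each of the $b_1$ diagonal entries of the Smith normal form by $p$.\eop

\section{Proofs of Theorems A and B}

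\noindent\textbf{Proof of Theorem A.} Fix a prime $p$, and let $\sigma\geq0$ be the largest integer with $L_{p^\sigma}\neq\emptyset$. By Lemma 2.1 we have $n_{p^s}\geq1$ for $s\leq\sigma$, and $n_{p^s}\leq0$ for $s>\sigma$. For $s\leq\sigma$ let $L^{(s)}$ be the link $L_{p^s}$ with its weights and degrees divided by $p^s$.

For $1\leq s\leq\sigma$, the fixed set of $\mu_p$ in $L^{(s-1)}$ is $L^{(s)}$ with its weights and degrees multiplied by $p$. Lemmas 4.1 and 4.2 give
\begin{equation}
\gamma^e_j(L^{(s-1)})-\gamma^e_j(L^{(s)})=\begin{cases}1&\text{if $n_{p^s}-e$ is odd and $j\leq b_{p^s}$,}\\0&\text{otherwise.}\end{cases}\tag{5.1}
\end{equation}
The group $\mu_p$ has no fixed point on $L^{(\sigma)}$. By ii) of Lemma 4.1,
\begin{equation}
\gamma^0_1(L^{(\sigma)})=-\sum_{s>\sigma}n_{p^s},\tag{5.2}
\end{equation}
and all the other $\gamma^e_j(L^{(\sigma)})$ vanish. Take $e\equiv n \bmod 2$. Adding the relations (5.1), and comparing with (1.2), we obtain
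\[
\gamma_j^e(L)=\sum_{s\geq1}\delta_j(p^s).
\]
By Lemma 3.3 and Poincar\'e duality, $\Gamma^e(L)$ is the torsion subgroup of $H_{n-1}(L)$. This proves (1.3).\eop

\head{Proof of Theorem B.} Here $n=N-1$. Let $p^a$ be the exact power of $p$ dividing $d$, and let $k=p^s$ with $s\geq1$.

If $s>a$, then $n_k\geq0$ and $L_k$ is the unit sphere of $V_k$. So either $n_k=0$ or $b_k=0$, and $\delta_j(k)=0$ for all $j$.

If $s\leq a$, put $l=a-s+1$ and $I=I(p^l)$. Since $u_i=d/\gcd(d,w_i)$, we have $k\mid w_i$ if and only if $i\in I$. Hence $n_k=|I|-1$ and $n-n_k=N-|I|$. We claim that
\begin{equation}
\delta_j(k)=\begin{cases}1&\text{if $N-|I|$ is odd and $\kappa_I\geq j$,}\\0&\text{otherwise.}\end{cases}\tag{5.3}
\end{equation}
For $|I|\geq2$ this holds because $b_k=\kappa_I$, by the formula of Milnor and Orlik applied to $f|V_k$. For $I=\{i\}$ we have $n_k=0$, so $L_k$ is empty and $f$ contains a power of $z_i$. Then $v_i=1$ and $\kappa_I=0$, and both sides vanish. For $I=\emptyset$ we have $n_k=-1$ and $\kappa_I=1$. Both sides are then $1$ when $N$ is odd and $j=1$, and are $0$ otherwise.

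As $s$ runs through $1,\dots,a$, so does $l$. For $l>a$ the set $I(p^l)$ is all of $\{1,\dots,N\}$. By (5.3) and Lemma 2.2, the sum $\sum_s\delta_j(p^s)$ is therefore the exponent of $p$ in the product of the $c_I$ with $N-|I|$ odd and $\kappa_I\geq j$. Theorem B now follows from Theorem A.\eop

\section{The monodromy, and examples}

We return to a single polynomial $f$ of degree $d$. The Milnor fibre $F=f^{-1}(1)$ has the homotopy type of a wedge of $(N-1)$-spheres \cite{Mi}. The monodromy is the action of the generator $t=e^{2\pi i/d}$ of $\mu_d$, and it makes the \textsl{Milnor lattice} $M=\widetilde H_{N-1}(F)$ a module over $\Z[t]/\langle t^d-1\rangle$. The polynomials with given weights and degree and with an isolated singularity form a connected family. Hence the module $M$ depends only on the weights and the degree.

Let $A$ be $\Z$ or the ring $\Z_p$ of $p$-adic integers, and let $R=A[t]/\langle t^d-1\rangle$. An \textsl{$R$-lattice} is an $R$-module that is free of finite rank over $A$. Call it \textsl{standard} if it is isomorphic to
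\begin{equation}
A[t]/\langle g_1\rangle\oplus\cdots\oplus A[t]/\langle g_m\rangle,\qquad g_m\mid\cdots\mid g_1\mid t^d-1,\tag{6.1}
\end{equation}
with monic $g_j$. The $g_j$ are the invariant factors of $t$ over the fraction field of $A$. Thus every lattice is rationally isomorphic to exactly one standard lattice. Let $O$ be the standard lattice with $O\otimes\Q\cong M\otimes\Q$. Orlik's monodromy conjecture \cite{O} states that $M\cong O$.

\head{Theorem C.} \textsl{For every weighted homogeneous isolated hypersurface singularity there are isomorphisms of $\Z[t]$-modules}

\textsl{i) $M\otimes\Z_p\cong O\otimes\Z_p$ for each prime $p$;}

\textsl{ii) $M\oplus M\cong O\oplus O$.}

\noindent\textsl{Moreover, $M\cong O$ in each of the following cases:}

\textsl{iii) the $u_i$ are totally ordered by divisibility, as happens when $d$ is a prime power;}

\textsl{iv) $N\leq3$.}

\bigskip

We use two facts about lattices over the commutative order $\Z[t]/\langle t^d-1\rangle$; see \cite[\S31, \S51]{CR}. Two lattices are in the same \textsl{genus} if they become isomorphic over every $\Z_p$.

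\begin{quote}
(G) A lattice in the genus of $X\oplus Y$ is a direct sum of a lattice in the genus of $X$ and one in the genus of $Y$.

(J) (Jacobinski) If $X\oplus Z\cong Y\oplus Z$, and $Z$ is a direct summand of a sum of copies of $Y$, then $X\cong Y$.
\end{quote}

\noindent The Eichler condition needed in (J) holds here, because the rational endomorphism algebras are products of matrix algebras over fields.

\head{Lemma 6.1.} \textsl{Let $0\to X\to Q\to Y\to0$ be an exact sequence of $R$-lattices. Assume that $Q$ is projective if $A=\Z_p$, and stably free if $A=\Z$. If $Y$ is standard, then so is $X$.}

\head{Proof.} Let $Y$ be given by (6.1). The kernel of the evident map $R^m\to Y$ is isomorphic to
\[
Y'=\bigoplus_jA[t]/\langle(t^d-1)/g_j\rangle,
\]
which is standard. By Schanuel's lemma, $X\oplus R^m\cong Y'\oplus Q$.

Let $A=\Z_p$. Then $R$ is a product of complete local rings. A lattice is standard if and only if, over each local factor, it is a sum of cyclic lattices whose annihilators form a chain. Over a local factor $Q$ is free, and nonzero cyclic modules are indecomposable. So $Y'\oplus Q$ is standard, and by the Krull--Schmidt theorem so is its summand $X$.

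Let $A=\Z$. After enlarging $m$, the lattice $X\oplus R^m$ is the sum of $Y'$ and a free module, and hence is standard. Let $X_0$ be the standard lattice rationally isomorphic to $X$. Then $X\oplus R^m\cong X_0\oplus R^m$. Reduce this modulo the minimal polynomial $g$ of $t$ on $X$, to obtain
\[
X\oplus(R/gR)^m\cong X_0\oplus(R/gR)^m.
\]
Since $R/gR$ is a summand of $X_0$, (J) gives $X\cong X_0$.\eop

\bigskip

The next lemma rests on the comparison of a chain complex with that of a fixed set modulo projective modules, a method due to Swan \cite{S}. The empty set is given the reduced homology $A$ in degree $-1$.

\head{Lemma 6.2.} \textsl{Let $B'\subset B$ be a pair of finite $\mu_d$-CW complexes. Suppose that their reduced homologies over $A$ are lattices $Y$ and $X$, concentrated in degrees $e'$ and $e$ respectively, with $e'<e$. Assume that the isotropy groups outside $B'$ are trivial if $A=\Z$, and of order prime to $p$ if $A=\Z_p$. If $Y$ is standard, then so is $X$.}

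\head{Proof.} The relative chain complex $Q_*$ of the pair is a finite complex of projective $R$-modules, which are free if $A=\Z$. Its homology is $X$ in degree $e$ and $Y$ in degree $e'+1$. If $e=e'+1$, it is an extension of $Y$ by $X$ in this single degree.

The exact part of $Q_*$ below degree $e'+1$ splits off by projectivity. The quotient of $Q_e$ by the boundaries is a lattice. Hence the exact part above degree $e$ splits off too, as one sees by taking $A$-duals. We are left with an exact sequence
\[
0\to X\to Q'_e\to\cdots\to Q'_{e'+1}\to Y\to0,
\]
in which the $Q'_i$ are projective, and stably free if $A=\Z$. Now apply Lemma 6.1 a total of $e-e'$ times.\eop

\head{Proof of Theorem C.} The fibre $F$ retracts equivariantly to a compact $\mu_d$-manifold with boundary, so we may treat it as a finite $\mu_d$-CW complex. Let $k\mid d$. At a point of $V_k$ the functional $df$ is $\mu_k$-invariant, so it vanishes on the invariant complement of $V_k$. Hence $f|V_k$ has no critical point outside the origin. The fixed set $F\cap V_k$ of $\mu_k$ is the Milnor fibre of $f|V_k$, with weights $w_i/k$ and degree $d/k$, and $t$ acts on it as the monodromy. If $V_k=0$ this set is empty, and its reduced homology is standard.

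\smallskip
i) We use induction on the exponent of $p$ in $d$. If $p\nmid d$, then $R$ is a product of discrete valuation rings and every lattice is standard. Let $p\mid d$. If $V_p=\C^N$, divide the weights and the degree by $p$. Otherwise apply Lemma 6.2 to $F\cap V_p\subset F$.

\smallskip
ii) Write $O=\bigoplus O_j$ with $O_j=\Z[t]/\langle g_j\rangle$. By i) and (G) we have $M\cong\bigoplus J_j$, where $J_j$ is an invertible $O_j$-module. Let $M^\vee=\mathrm{Hom}(M,\Z)$, with $t$ acting by its transpose. Since $O_j^\vee\cong O_j$, we get $M^\vee\cong\bigoplus J_j^{-1}$. The ring $O_j$ has dimension one, so $J_j\oplus J_j^{-1}\cong O_j^2$. Thus
\[
M\oplus M^\vee\cong O\oplus O.
\]
The Seifert form on $M$ is unimodular and invariant under $t$. It identifies $M^\vee$ with the lattice $M$ on which $t$ acts by $t^{-1}$. Real points are Zariski dense in the space of polynomials of degree $d$, so we may choose $f$ with real coefficients. Complex conjugation on $F$ then conjugates $t$ to $t^{-1}$. Hence $M^\vee\cong M$.

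\smallskip
For iii) and iv) we divide the weights and the degree by their greatest common divisor, so that $d=\mathrm{lcm}(u_1,\dots,u_N)$. The element $t$ acts on $z_i$ by a root of unity of order $u_i$.

\smallskip
iii) We use induction on $N$. The case $d=1$ is trivial. Otherwise let $u$ be the largest of the $u_i$ below $d$, or $u=1$ if there is none. Then $V_{d/u}$ is a proper subspace, and $\mu_d$ acts freely outside it. Apply Lemma 6.2, with $A=\Z$, to $F\cap V_{d/u}\subset F$.

\smallskip
iv) If $f$ has a linear term, then $M=0$. If it has a term $z_iz_j$ with $i\neq j$, then its Hessian has corank at most one. The singularity is then of type $A_m$, which is covered by \cite{HM}. Exclude these cases. As the singularity is isolated, for each $i$ we can choose in $f$ a monomial $z_i^{a}$ or $z_i^{a}z_j$, with $j\neq i$ and $a\geq2$. In the second case write $z_i\to z_j$, and note that $u_j\mid u_i$.

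If no two arrows have the same target, the sum of the chosen monomials is a Thom--Sebastiani sum of chain and cycle types with the same weights. Then $M\cong O$ by \cite{HM}. Otherwise $N=3$, and the variables can be named so that $y\to x$ and $z\to x$. If $x\to y$ or $x\to z$, then iii) applies. It also applies if one of $u_y,u_z$ divides the other. So we may assume that $f$ contains
\[
x^a,\quad xy^b,\quad xz^c,
\]
the first with coefficient $1$, and that neither of $u_y,u_z$ divides the other. Here $u_x=a$ divides both $u_y$ and $u_z$.

The group $\mu_d$ acts freely on $F$ outside $F'=F_y\cup F_z$, where $F_y=F\cap\{z=0\}$ and $F_z=F\cap\{y=0\}$. These two curves are fixed sets of subgroups, and hence are connected Milnor fibres. They meet in the finite set $F_0=\{x^a=1\}$ on the $x$-axis. By Lemma 6.2 it suffices to show that
\begin{equation}
H_1(F')=\ker\bigl(H_1(F_y,F_0)\oplus H_1(F_z,F_0)\to\widetilde H_0(F_0)\bigr)\tag{6.2}
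\end{equation}
is standard. Put
\[
g=\frac{t^a-1}{t-1},\qquad U=t^{u_y}-1,\qquad W=t^{u_z}-1,\qquad G=t^{\gcd(u_y,u_z)}-1.
\]
Then $g\mid G$, and $\langle U,W\rangle=\langle G\rangle$ in $\Z[t]$. The module $\widetilde H_0(F_0)\cong\Z[t]/\langle g\rangle$ is generated by $(t-1)[x_0]$, where $x_0$ is the point $x=1$.

The polynomials in $x,y$ of degree $d$ that have an isolated singularity and restrict to $x^a$ on the $x$-axis form a connected family. So we may compute the pair $(F_y,F_0)$ from $x^a+xy^b$. The coordinate $x$ then presents $F_y$ as a $b$-fold covering of $\C\setminus\{0\}$, totally branched at the points of $F_0$. It retracts equivariantly to the preimage of the unit circle, which is a graph with vertex set $F_0$. Hence $H_1(F_y,F_0)$ is free over $\Z[t]/\langle U\rangle$, with a basis of edges lying over the arc from $x_0$ to $tx_0$. Each of these has boundary $(t-1)[x_0]$. After subtracting the first from the others, only the first has nonzero boundary. The same holds for $F_z$.

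It follows that (6.2) is a sum of copies of $\Z[t]/\langle U\rangle$ and $\Z[t]/\langle W\rangle$, together with one copy of
\[
K=\{(\xi,\xi')\in\Z[t]/\langle U\rangle\oplus\Z[t]/\langle W\rangle:\ \xi\equiv\xi'\bmod g\}.
\]
In the generators $(1,1)$ and $(0,g)$, the relations of $K$ are the columns of
\[
\begin{pmatrix}U&0\\-U/g&W/g\end{pmatrix}=\frac Gg\begin{pmatrix}gU/G&0\\-U/G&W/G\end{pmatrix}.
\]
A $2\times2$ matrix with a unimodular row is equivalent to $\mathrm{diag}(1,\det)$. So the matrix above is equivalent over $\Z[t]$ to $\mathrm{diag}(G/g,\,UW/G)$. Likewise, after one row is added to the other, $\mathrm{diag}(U,W)$ is seen to be equivalent to $\mathrm{diag}(G,\,UW/G)$. Apply the latter equivalence until one of $U,W$, say $W$, no longer occurs. The polynomials that remain belong to the chain
\[
G/g\ \mid\ G\ \mid\ U\ \mid\ UW/G\ \mid\ t^d-1.
\]
Hence (6.2) is standard.\eop

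\head{Example 6.3.} The polynomial
\[
f=z_1^{36}+z_1z_2^7+z_1z_3^5+z_2^3z_3^3+z_4^5+z_5^5+z_6^5
\]
has an isolated singularity, with weights $(5,25,35,36,36,36)$ and degree $180$. No sum of chain and cycle types has these weights, because both arrows $z_2\to z_1$ and $z_3\to z_1$ are forced. Here $n=5$, and (1.4) gives $b_1=288$. The prime powers that contribute to (1.3) are
\[
k=5:\ \ (n_k,b_k)=(2,24);\qquad\quad k=2,3,4,9:\ \ (n_k,b_k)=(2,12).
\]
Therefore
\[
H_4(L)\cong\Z^{288}\oplus(\Z/180)^{12}\oplus(\Z/5)^{12}.
\]
\eop

\head{Example 6.4.} Let $L$ be defined by two general equations of degrees $3$ and $8$, with weights $(1,1,1,1,2,2,2,2)$. Then $n=6$. The fixed set $L_2$ is the link of a smooth quartic surface, so $n_2=3$ and $b_2=21$. We also have $n_3=n_4=n_8=-1$, and $n_k=0$ for all the other prime powers $k$. By Theorem A the torsion subgroup of $H_5(L)$ is
\[
\Z/24\oplus(\Z/2)^{20}.
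\]
\eop

\end{document}
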